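\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\T{\mathcal{T}}
\def\Mod{\mathrm{Mod}}
\def\Z{\mathbb{Z}}
\def\ab{\mathrm{ab}}

\title{Free subgroups of mapping class groups and hyperbolic groups with unsolvable membership problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a hyperbolic group containing a free subgroup of rank two, and a closed surface subgroup, whose membership problems are unsolvable. In the same group, no algorithm decides whether given elements generate a free group. The group is virtually special, so free and surface subgroups of this kind also occur in a right-angled Artin group and in every mapping class group of sufficiently large genus, and freeness is undecidable there too. As a consequence, we obtain closed surface subgroups whose orbits in Teichm\"uller space are distorted beyond every recursive bound.
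\end{abstract}

\section{Introduction}

Let $S$ be a closed orientable surface, with mapping class group $\Mod(S)$ and Teichm\"uller space $\T(S)$. Subgroups generated by high powers of mapping classes are well understood. For independent pseudo-Anosov classes they are free, by McCarthy \cite{mccarthy} and Ivanov \cite{ivanov}. For an irredundant collection of classes with connected supports they are right-angled Artin groups, by Koberda \cite{koberda}. Clay, Leininger and Mangahas \cite{clm} proved that, for suitable nonannular supports, these right-angled Artin groups are quasi-isometrically embedded in $\Mod(S)$ and in $\T(S)$. Runnels \cite{runnels} extended the statement about $\Mod(S)$ to include Dehn twists.

Two questions remain if one does not pass to powers. Can one tell whether given mapping classes generate a free group, or a right-angled Artin group? If they do, is there any bound at all on the distortion of that group? Since $\Mod(S)$ has solvable word problem, a subgroup has recursively bounded distortion exactly when its membership problem is solvable.

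Subgroups with unsolvable membership problem are known, but they are complicated as abstract groups. Those of Mihailova \cite{mihailova} in a product of free groups, and those of Rips \cite{rips} in hyperbolic groups, are not finitely presented. Bridson \cite{bridson} found finitely presented examples in right-angled Artin groups and mapping class groups, but these are fiber products and contain $\Z^2$. (For recent work on membership in these groups, see \cite{kazachkov}.) For free subgroups, the largest distortion we know of in the literature is that of the hydra groups of Dison and Riley \cite{hydra} and their hyperbolic versions, due to Brady, Dison and Riley \cite{hyphydra}. The lower bounds there are Ackermann functions, which are recursive.

In this paper we answer both questions in the negative.

\begin{theorem} \label{T:main}
Let $S$ be a closed surface of sufficiently large genus.
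\begin{enumerate}
\item[(1)] $\Mod(S)$ has a finitely generated free subgroup with unsolvable membership problem.
\item[(2)] For some $r$, no algorithm decides whether $r$ given elements of $\Mod(S)$ generate a free group. Likewise, no algorithm decides whether they are a free basis, or whether they generate a right-angled Artin group.
\end{enumerate}
The distortion of the subgroup in (1) has no recursive upper bound, whether it is measured in $\Mod(S)$ or in $\T(S)$ with the Teichm\"uller or Weil--Petersson metric. There is also a right-angled Artin group with properties (1) and (2).
\end{theorem}

We deduce this from a theorem about hyperbolic groups. The question of how distorted a hyperbolic subgroup of a hyperbolic group can be goes back to Gromov \cite{gromov}; see \cite{mitra,bbd,hyphydra}. To our knowledge, the following gives the first finitely presented subgroups of a hyperbolic group with unsolvable membership problem.

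\begin{theorem} \label{T:hyperbolic}
There is a torsion-free hyperbolic group $G$, given by a finite $C'(1/6)$ presentation, which contains a free group of rank two and a genus two surface group, each with unsolvable membership problem. Furthermore, $G$ has property (2) of Theorem \ref{T:main}.
\end{theorem}

\noindent {\bf Remarks.}

\smallskip
\noindent
1. A group that virtually embeds in a right-angled Artin group embeds in $\Mod(S)$ for infinitely many closed surfaces $S$ \cite[Section 5]{bridson}. This applies to $G$, so for those surfaces the subgroup in Theorem \ref{T:main}(1) can be generated by two mapping classes.

\smallskip
\noindent
2. Every right-angled Artin group embeds in a pure braid group \cite{kimkoberda}. So (1) and (2) also hold in braid groups with enough strands.

\smallskip
\noindent
3. We do not estimate the genus in Theorem \ref{T:main}, and we do not arrange for the subgroups to be purely pseudo-Anosov. Part (2) concerns given elements. It does not settle whether one can decide if a given right-angled Artin group has {\em some} embedding in $\Mod(S)$.

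\bigskip

Within hyperbolic groups, the isomorphism type of the subgroup gives essentially no protection.

\begin{corollary} \label{C:every}
Every torsion-free nonelementary hyperbolic group embeds in a hyperbolic group as a subgroup with unsolvable membership problem.
\end{corollary}

The surface subgroups constructed in \cite{clm} have quasi-isometrically embedded orbits in $\T(S)$. The same right-angled Artin subgroups of $\Mod(S)$ also contain surface subgroups at the opposite extreme.

\begin{corollary} \label{C:surface}
If $S$ has sufficiently large genus, then $\Mod(S)$ has a closed surface subgroup with unsolvable membership problem. Its distortion in $\T(S)$ has no recursive upper bound for either metric. The associated surface bundle over a surface has injective monodromy, and its fundamental group has unsolvable conjugacy problem.
\end{corollary}

\subsection{Plan of the paper}

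Section \ref{S:notation} collects definitions and three standard lemmas, and ends with the precise statement from which everything else follows (Theorem \ref{T:main2}).

In Section \ref{S:queue} we simulate a counter machine by a machine that deletes letters from the front of a word and appends letters at the back. Its steps extend to an action of a free group $K$, and the orbit of the halting configuration is free. In Section \ref{S:markers} we realize this action by conjugation in a free-by-free group $Q$. This already gives a free subgroup of $Q$ with unsolvable membership problem.

The group $Q$ is not hyperbolic, so in Section \ref{S:proof} we pad its relators with long words in two new letters $x,y$, and add these letters to the subgroup. Two things must then be checked. The enlarged subgroup must still be free, which we see in nilpotent quotients. It must also absorb all the padding created during a computation, which holds because everything in a queue eventually reaches the front. Theorem \ref{T:hyperbolic} and Corollary \ref{C:every} are proved in Section \ref{S:hyperbolic}, and the statements about mapping class groups in Section \ref{S:mod}.

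Several ingredients come from elsewhere. Consuming a word from the front, and putting the padding letters into the subgroup, are ideas from the hydra groups \cite{hydra,hyphydra}. The padding is that of Rips \cite{rips}, and the use of nilpotent quotients follows Stallings \cite{stallings}. Our machines are variants of tag systems \cite{cockeminsky}, and we orient their configuration graphs as Goldstein and Turner \cite{goldsteinturner} do in studying fixed subgroups. We recall the idea of running a tag system on a free group from a recent preprint of A. Carvalho on the Post correspondence problem. We have not been able to consult that preprint, and use no result from it.

\section{Notation and terminology} \label{S:notation}

\subsection{Membership and distortion}

Elements of a finitely generated group $G$ are given to algorithms as words in a fixed finite generating set. A finitely generated subgroup $H<G$ has {\em solvable membership problem} if some algorithm decides whether a given element of $G$ lies in $H$. The {\em distortion} of $H$ in $G$ is the function
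\[ n \mapsto \max\{\, |h|_H : h\in H,\ |h|_G\le n \,\}. \]
If $H$ acts on a metric space with base point $o$, its distortion there is defined in the same way, with $d(o,ho)$ in place of $|h|_G$.

\begin{lemma} \label{L:transfer}
Suppose $H<G$ has unsolvable membership problem.
\begin{enumerate}
\item[(a)] The same is true in every finitely generated group containing $G$.
\item[(b)] If $G'<G$ has finite index, then $H\cap G'$ has unsolvable membership problem in $G'$.
\item[(c)] If $G$ has solvable word problem, then the distortion of $H$ has no recursive upper bound.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), rewrite the generators of $G$ in those of the larger group. For (b), let $h_1,\ldots,h_m$ be coset representatives for $H\cap G'$ in $H$. Then $g\in H$ if and only if some $h_i^{-1}g$ lies in $H\cap G'$. One can test whether an element lies in $G'$ and, if so, rewrite it in the generators of $G'$. For (c), a recursive bound would reduce the question whether $g\in H$ to finitely many instances of the word problem.
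\end{proof}

\subsection{Small cancellation}

A {\em piece} of a set of cyclically reduced relators is a common initial subword of two distinct cyclic permutations of the relators and their inverses. The set is $C'(1/6)$ if every piece of a relator has less than one sixth of its length. A finite $C'(1/6)$ presentation defines a hyperbolic group, which is torsion-free if no relator is a proper power; see \cite{lyndonschupp,gromovhyp}.

Given letters $x,y$ and an integer $\ell\ge1$, put
\[ J_j = J_j(x,y) = y\Big(\prod_{i=j\ell+1}^{j\ell+\ell} x^i y x^{-i} y^{-1}\Big)y^{-1}, \qquad j=1,2,\ldots \]
Each $J_j$ lies in the commutator subgroup of the free group on $x,y$.

\begin{lemma} \label{L:rips}
Let $u_1,\ldots,u_m$ be nonempty reduced words in an alphabet containing $x$ and $y$, none beginning with $y$ or ending with $y^{-1}$. For all large $\ell$, the words $u_jJ_j^{-1}$ are cyclically reduced, satisfy $C'(1/6)$, and are not proper powers. Moreover, $J_1,\ldots,J_m$ freely generate a free group.
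\end{lemma}

\begin{proof}
The word $J_j^{-1}$ begins with $y$ and ends with $y^{-1}$, so the relators are cyclically reduced. A {\em signature} is a maximal power of $x$ in some $J_j^{\pm1}$, together with the letter on each side of it. Each exponent $i$ gives four signatures, and these are distinct words. Once $\ell$ exceeds every $|u_j|$, each signature therefore occurs exactly once in the cyclic words $(u_jJ_j^{-1})^{\pm1}$. So no relator is a proper power, and no piece contains a signature.

A subword of the $j$th relator containing no signature meets at most two of the powers of $x$ in $J_j^{-1}$. Its length is thus at most $|u_j|+2(j+1)\ell+4$. Since $|J_j|\ge 2j\ell^2$, we get $C'(1/6)$ for large $\ell$. The same estimate shows that less than half of each factor cancels in a nontrivial product $J_i^{\pm1}J_j^{\pm1}$, which proves the last claim.
\end{proof}

\subsection{The lower central series}

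We write $\gamma_1N=N$ and $\gamma_{n+1}N=[N,\gamma_nN]$. If $N$ is free, of any rank, then $\bigcap_n\gamma_nN=1$, and $\bigoplus_n\gamma_nN/\gamma_{n+1}N$ is naturally the free Lie ring on $N^{\ab}$ \cite[Chapter 5]{mks}.

\begin{lemma} \label{L:magnus}
Let $N_1,N_2$ be free groups, let $n\ge2$, and let $f\colon N_1\to N_2/\gamma_nN_2$ be a homomorphism. Suppose the induced map $N_1^{\ab}\to N_2^{\ab}$ sends a basis injectively into a basis. Then $\ker f=\gamma_nN_1$. If that induced map is also onto, then $f$ is onto.
\end{lemma}

\begin{proof}
A split injection of free abelian groups induces an injection of free Lie rings, and an isomorphism induces an isomorphism. So $f$ induces an injection, respectively an isomorphism, on $\gamma_i/\gamma_{i+1}$ for each $i<n$. The lemma follows by induction along the series.
\end{proof}

\subsection{The main construction}

We can now state what we will construct.

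\begin{theorem} \label{T:main2}
There are a group $G_0$, words $h_1,\ldots,h_m$, a computable sequence of words $g_0,g_1,\ldots$, and a nonrecursive set $I$ of natural numbers, with the following properties.
\begin{enumerate}
\item[(1)] $G_0$ has a finite $C'(1/6)$ presentation whose relators have length more than $12$ and are not proper powers. The $h_i$ are reduced words of length at most $2$ in its generators.
\item[(2)] $h_1,\ldots,h_m$ freely generate a free subgroup $H<G_0$.
\item[(3)] If $n\in I$, then $g_n\in H$.
\item[(4)] If $n\notin I$, then $h_1,\ldots,h_m,g_n$ freely generate a free group of rank $m+1$.
\end{enumerate}
In particular $g_n\in H$ if and only if $n\in I$, so $H$ has unsolvable membership problem.
\end{theorem}

\section{Queue machines} \label{S:queue}

\subsection{A machine with unsolvable halting problem}

A {\em queue machine} consists of a finite alphabet $\Sigma$, a {\em shift} $\epsilon(a)\in\Z/6$ for each $a\in\Sigma$, and a positive, possibly empty, word $v(a,p)$ over $\Sigma$ for each $a\in\Sigma$ and $p\in\Z/6$. We require that
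\begin{equation} \label{E:noself}
\text{the letter $a$ does not occur in $v(a,p)$.}
\end{equation}
The machine acts on pairs $(w,p)$, where $w$ is a positive word and $p\in\Z/6$. One step is
\[ (aw,\,p)\ \longmapsto\ (w\,v(a,p),\ p+\epsilon(a)). \]
The {\em run} from a pair is obtained by repeating this step. It stops if the word becomes empty. We denote the empty word by $1$.

\begin{lemma} \label{L:machine}
There are a queue machine, a computable sequence of positive words $w_n$, and a nonrecursive set $I$ with the following property. If $n\in I$, the run from $(w_n,0)$ stops at $(1,0)$. If $n\notin I$, the run is infinite and never visits a pair twice.
\end{lemma}

\begin{proof}
A two-counter machine has finitely many states, including an initial state $q_0$ and a halting state. Each nonhalting state carries one of two kinds of instruction. It either adds $1$ to a counter and moves to a given state, or it tests a counter, subtracts $1$ if the counter is positive, and moves to a state depending on the outcome. By Minsky \cite[Chapter 14]{minsky}, there is such a machine for which the set $I$ of those $n$ such that it halts from counter values $(n,0)$ is not recursive.

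If the counters hold $i$ and $j$ after $t$ steps, record the integer $N=2^i3^j5^t$. One step replaces $(q,N)$ by $(q',cN/d)$, where $c\in\{5,10,15\}$, and $d\in\{1,2,3\}$ divides $N$. Here $q'$, $c$ and $d$ depend only on $q$ and on the residue $\rho$ of $N$ modulo $6$. For the halting state $q$, put $q'=q$, $c=0$ and $d=1$.

Our alphabet has letters $X_q$, $Y_q$ and $Z_{q,\rho}$, for all states $q$ and all $\rho\in\Z/6$. The rules are as follows, where $q',c,d$ are those associated with $(q,\rho)$.
\[
\begin{array}{c|c|l}
a & \epsilon(a) & v(a,p)\\ \hline
X_q & 1 & Y_q\\
Y_q & 0 & Z_{q,p}\\
Z_{q,\rho} & -1 & X_{q'}^{\,c} \text{ if $d$ divides $p$, and empty otherwise}
\end{array}
\]
Divisibility of $p$ by $d$ makes sense because $d$ divides $6$. Condition \eqref{E:noself} is clear. Three rounds of $N$ steps each give
\[ (X_q^N,0)\ \to\ (Y_q^N,\rho)\ \to\ (Z_{q,\rho}^N,\rho)\ \to\ (X_{q'}^{cN/d},0). \]
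For the last round, note that $p$ runs through the residues of $N,N-1,\ldots,1$, and exactly $N/d$ of these numbers are divisible by $d$.

Let $w_n=X_{q_0}^{2^n}$. If $n\in I$, the run reaches the halting state and then, three rounds later, the pair $(1,0)$. If $n\notin I$, the run is infinite, and it contains words whose lengths are divisible by arbitrarily large powers of $5$. So it is not eventually periodic, and being deterministic it never repeats.
\end{proof}

We fix this machine for the rest of the paper.

\subsection{The configuration graph}

Let $E$ be the free group on $\Sigma$. A {\em configuration} is any element of $E\times\Z/6$, so that inverse letters are now allowed. Let $K$ be the free group on symbols $k_a$, $a\in\Sigma$. It acts on configurations by
\begin{equation} \label{E:action}
k_a\cdot(w,p)=(a^{-1}w\,v(a,p),\ p+\epsilon(a)).
\end{equation}
This map is a bijection, since from its value one recovers first $p$ and then $w$. Write $c_*=(1,0)$ and $c_n=(w_n,0)$.

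\begin{proposition} \label{P:orbits}
The stabilizer of $c_*$ in $K$ is trivial. If $n\in I$, then $c_n\in K\cdot c_*$. If $n\notin I$, then $c_n\notin K\cdot c_*$, and the stabilizer of $c_n$ is trivial.
\end{proposition}

\begin{proof}
Form the graph whose vertices are the configurations, with an edge joining $c$ to $k_a\cdot c$ for each $c$ and $a$. Its components are the orbits, and the fundamental group of the component of $c$ is the stabilizer of $c$.

Consider the edge joining $(w,p)$ to $(w',p')$, where $w'=a^{-1}wv$ and $v=v(a,p)$. Taking $w$ and $w'$ reduced, we claim that exactly one of the following holds:
\[ \text{(i) $w$ begins with $a$;}\qquad\qquad \text{(ii) $w'$ begins with $a^{-1}$.} \]
For any reduced word $u$, the reduced form of $uv$ either begins with the first letter of $u$ or is a suffix of $v$. If $w=au$ as a reduced word, then $u$ does not begin with $a^{-1}$. Since $v$ is positive, neither does $w'=uv$. If $w$ does not begin with $a$, then by \eqref{E:noself} neither does $wv$, so $w'$ begins with $a^{-1}$. This proves the claim.

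Direct the edge away from $(w,p)$ in case (i), and away from $(w',p')$ in case (ii). A vertex $(w,p)$ with $w\ne1$ then has exactly one outgoing edge, determined by the first letter of $w$. A vertex $(1,p)$ has none. So each vertex has a unique maximal directed path, which we call its {\em forward path}. When $w$ is positive, the forward path is the run of the machine.

Since no vertex has two outgoing edges, a path without backtracking first follows the directions of its edges and then opposes them. There are two consequences. First, the forward paths of any two vertices in one component eventually merge. Second, every embedded cycle is a directed cycle. Therefore, if a component is not a tree, all its forward paths are infinite and eventually periodic.

The forward path of $c_*$ is a single vertex. So its component is a tree, and consists of the vertices whose forward paths end at $c_*$. By Lemma \ref{L:machine}, this component contains $c_n$ exactly when $n\in I$. If $n\notin I$, the forward path of $c_n$ is not eventually periodic, so its component is also a tree.
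\end{proof}

\section{Markers in a free-by-free group} \label{S:markers}

Let $F_0$ be the free group on $\Sigma$ together with six {\em markers} $m_p$, $p\in\Z/6$. For $a\in\Sigma$, define $\theta_a\colon F_0\to F_0$ to be the identity on $E$, with
\[ \theta_a(m_p)=v(a,p)\,m_{p+\epsilon(a)}\,v(a,p)^{-1}. \]
This permutes the markers and conjugates each by an element of $E$, so it is an automorphism. Let $T$ be the free group on symbols $s_a$, $a\in\Sigma$, and set
\[ Q=F_0\rtimes T, \qquad s_afs_a^{-1}=\theta_a(f). \]

The elements $a^{-1}s_a$ map to a basis of $T$ under $Q\to T$. So we may regard $K$ as a subgroup of $Q$ by setting $k_a=a^{-1}s_a$, and then $K\cap F_0=1$.

For a configuration $c=(w,p)$, put $m_c=w\,m_p\,w^{-1}$. These elements form a free basis for the normal closure of the markers in $F_0$. Comparing with \eqref{E:action}, we have
\begin{equation} \label{E:conjugation}
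k\,m_c\,k^{-1}=m_{k\cdot c}\qquad\text{for all } k\in K.
\end{equation}

\begin{proposition} \label{P:Q}
Let $C$ be a set of configurations that lie in distinct $K$-orbits and have trivial stabilizers. Then the elements $k_a$ $(a\in\Sigma)$ and $m_c$ $(c\in C)$ freely generate a free subgroup $L<Q$, and $L\cap T=1$.
\end{proposition}

\begin{proof}
Let $\widehat L$ be the free group on symbols $k_a$ and $m_c$. It is a semidirect product $\widehat M\rtimes K$, where $\widehat M$ is free on the elements $k\,m_c\,k^{-1}$ with $k\in K$ and $c\in C$. By \eqref{E:conjugation} and the hypothesis on $C$, these map to distinct members of a free basis. So $\widehat M$ embeds in $F_0$. As $K$ embeds in $Q/F_0$, the group $\widehat L$ embeds in $Q$.

There is a homomorphism $Q\to E$ that is the identity on $E$ and kills the markers and $T$. It sends $k_a$ to $a^{-1}$, so it is injective on $K$. If $\mu k\in T$ with $\mu\in\widehat M$ and $k\in K$, applying this homomorphism gives $k=1$. Then $\mu\in F_0\cap T=1$.
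\end{proof}

\section{The proof of Theorem \ref{T:main2}} \label{S:proof}

\subsection{The group}

Let $B$ be the free group on two new letters $x,y$, and let $F=F_0*B$. Its basis is
\[ \mathcal B=\Sigma\cup\{m_p : p\in\Z/6\}\cup\{x,y\}. \]
Extend each $\theta_a$ to $F$ by the identity on $B$. Assign to the pairs $(a,f)\in\Sigma\times\mathcal B$ distinct words $J_{a,f}$ from the list $J_1(x,y),J_2(x,y),\ldots$. Define endomorphisms $\phi_a$ of $F$ by
\[ \phi_a(f)=\theta_a(f)\,J_{a,f}\qquad(f\in\mathcal B), \]
and let
\[ G_0=\big\langle\, \mathcal B,\ s_a\ (a\in\Sigma)\ \big|\ s_afs_a^{-1}=\phi_a(f)\ \ (a\in\Sigma,\ f\in\mathcal B)\,\big\rangle. \]
The relators can be written as $\big(\theta_a(f)^{-1}s_afs_a^{-1}\big)J_{a,f}^{-1}$. The word in parentheses is reduced, does not begin with $y$, and does not end with $y^{-1}$. By Lemma \ref{L:rips}, we may choose $\ell$ so that the presentation is as required in part (1) of Theorem \ref{T:main2}.

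Killing $x$ and $y$ defines a surjection $G_0\to Q$. We use the same letters for words and for their images in either group. Let $h_1,\ldots,h_m$ be the words
\[ k_a=a^{-1}s_a\ \ (a\in\Sigma),\qquad m_0,\qquad x,\qquad y. \]
Let $H<G_0$ be the subgroup they generate, and let $g_n=w_nm_0w_n^{-1}$.

\subsection{Freeness}

\begin{proposition} \label{P:free}
Suppose the images of $z_1,\ldots,z_t\in G_0$ freely generate a free subgroup $L<Q$ with $L\cap T=1$. Then $z_1,\ldots,z_t,x,y$ freely generate a free subgroup of $G_0$.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of the retraction $F\to F_0$. It is free on the elements $ubu^{-1}$, with $u\in F_0$ and $b\in\{x,y\}$. Write $e_{u,b}$ for the corresponding basis of $N^{\ab}$.

Each $\phi_a$ maps $N$ into $N$ and induces $\theta_a$ on $F/N=F_0$. Since $J_{a,b}\in[B,B]$, it acts on $N^{\ab}$ by
\[ e_{u,b}\mapsto e_{\theta_a(u),b}, \]
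which is a permutation of the basis. Fix $n\ge2$. By Lemma \ref{L:magnus}, $\phi_a$ induces an automorphism of $N/\gamma_nN$, and hence an automorphism of $F/\gamma_nN$. Letting $s_a$ act by this automorphism, we obtain a homomorphism
\[ \pi_n\colon G_0\to (F/\gamma_nN)\rtimes T \]
that sends each generator to its namesake.

The target is an extension of $Q$ by $N/\gamma_nN$, so $Q$ acts on $N^{\ab}$ by conjugation. This action is $q\cdot e_{u,b}=e_{q\cdot u,b}$, where $F_0$ acts on itself by left multiplication and $s_a$ acts by $\theta_a$. The stabilizer of $1\in F_0$ in $Q$ is $T$. Since $L\cap T=1$, the points $q\cdot1$ with $q\in L$ are distinct.

Now let $\widehat H=L*B$ be the free group on symbols $z_1,\ldots,z_t,x,y$, and let $\psi\colon\widehat H\to G_0$ be the natural map. Let $\widehat N$ be the normal closure of $B$ in $\widehat H$. Composing $\psi$ with $G_0\to Q$ shows that $\ker\psi\subset\widehat N$.

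The group $\widehat N$ is free on the elements $qbq^{-1}$, with $q\in L$ and $b\in\{x,y\}$. The map $\pi_n\psi$ sends $\widehat N$ into $N/\gamma_nN$, and the class of $\pi_n\psi(qbq^{-1})$ in $N^{\ab}$ is $e_{q\cdot1,b}$. These are distinct basis elements, so Lemma \ref{L:magnus} gives $\ker\psi\subset\gamma_n\widehat N$. This holds for every $n$, and therefore $\ker\psi=1$.
\end{proof}

By Proposition \ref{P:orbits}, the set $C=\{c_*\}$ satisfies the hypothesis of Proposition \ref{P:Q}. So does $C=\{c_*,c_n\}$ when $n\notin I$. Since $m_{c_*}=m_0$ and $m_{c_n}=g_n$, Proposition \ref{P:free} now gives parts (2) and (4) of Theorem \ref{T:main2}.

\subsection{Absorbing the padding}

It remains to prove part (3). Call $W\in F$ a {\em padded word} if it is a product of letters of $\Sigma$ and elements of $B$, with no inverse letters from $\Sigma$. Let $\overline W$ be the positive word obtained by deleting the elements of $B$. If $W$ is padded, then so is $\phi_a(W)$, and $\overline{\phi_a(W)}=\overline W$.

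The next lemma says that conjugating by a suitable element of $H$ deletes the first letter of a padded word.

\begin{lemma} \label{L:pop}
Let $W$ be a padded word with $\overline W=aw$, where $a\in\Sigma$. Then there are $h\in H$ and a padded word $W'$ with $\overline{W'}=w$ such that, in $G_0$,
\[ h\,(WfW^{-1})\,h^{-1}=W'\phi_a(f)W'^{-1}\qquad\text{for all } f\in F. \]
\end{lemma}

\begin{proof}
Write $W=b\,a\,W_1$, with $b\in B$ and $W_1$ padded. Put $h=k_ab^{-1}$ and $W'=J_{a,a}\,\phi_a(W_1)$. Since $\phi_a(a)=aJ_{a,a}$, we have
\[ hW=a^{-1}s_a\,aW_1=a^{-1}\phi_a(a)\phi_a(W_1)\,s_a=W's_a. \]
The lemma follows from $s_afs_a^{-1}=\phi_a(f)$.
\end{proof}

\begin{proposition} \label{P:absorb}
Let $W$ be a padded word.
\begin{enumerate}
\item[(a)] $WBW^{-1}\subset H$.
\item[(b)] If the run from $(\overline W,p)$ stops at $(1,0)$, then $Wm_pW^{-1}\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
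We prove (a) by induction on the length of $\overline W$. If $\overline W$ is empty, then $W\in B\subset H$. Otherwise, Lemma \ref{L:pop} conjugates $WBW^{-1}$ by an element of $H$ to $W'\phi_a(B)W'^{-1}$. This lies in $W'BW'^{-1}$, and $\overline{W'}$ is shorter than $\overline W$.

We prove (b) by induction on the length of the run. If the run has length zero, then $W\in B$ and $p=0$, so $Wm_0W^{-1}\in H$. Otherwise write $\overline W=aw$, and put $v=v(a,p)$ and $p'=p+\epsilon(a)$. By Lemma \ref{L:pop}, the element $Wm_pW^{-1}$ is conjugate by an element of $H$ to
\[ W'\phi_a(m_p)W'^{-1}=\big((W'v)\,m_{p'}\,(W'v)^{-1}\big)\big(W'J_{a,m_p}W'^{-1}\big). \]
The second factor lies in $H$ by (a). The word $W'v$ is padded, and $(\overline{W'v},p')=(wv,p')$ is the next pair in the run. So the first factor lies in $H$ by induction.
\end{proof}

If $n\in I$, then Lemma \ref{L:machine} and Proposition \ref{P:absorb}(b), with $W=w_n$, give $g_n\in H$. This completes the proof of Theorem \ref{T:main2}. \qed

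\section{Subgroups of hyperbolic groups} \label{S:hyperbolic}

\begin{proof}[Proof of Theorem \ref{T:hyperbolic}]
Let $D=\langle\alpha,\beta,\gamma,\delta\mid[\alpha,\beta][\gamma,\delta]\rangle$ be the genus two surface group. By the Freiheitssatz \cite{lyndonschupp}, any three of its generators freely generate a free group. Put $V_i=J_i(\alpha,\gamma)$ for $i=1,\ldots,m$, with a new large value of $\ell$. By Lemma \ref{L:rips}, the $V_i$ freely generate a subgroup of the free group $P=\langle\alpha,\gamma\rangle$. Since the $h_i$ are a free basis of $H$, identifying $h_i$ with $V_i$ defines an amalgamated product
\[ G_1=G_0*_HD. \]
Let $D'$ be a second copy of $D$, with generators $\alpha',\beta',\gamma',\delta'$, and set $G=G_1*D'$.

The relators of $G$ are those of $G_0$, the words $h_iV_i^{-1}$, and two surface relators. We check $C'(1/6)$. Each of the first two families satisfies it separately, by Theorem \ref{T:main2}(1) and Lemma \ref{L:rips}. A piece common to these two families is a subword of some $h_i^{\pm1}$. It has length at most $2$, while the relators involved have length more than $12$. Every cyclic subword of length two in the relator of $D$ involves $\beta$ or $\delta$, and these letters appear in no other relator. So the pieces of the surface relators have length $1$, which is less than $8/6$. No relator is a proper power, so $G$ is torsion-free and hyperbolic.

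In the amalgamated product we have $D\cap G_0=H$, and so also $P\cap G_0=H$. Thus $g_n\in D$ if and only if $n\in I$, and the same holds for $P$. Both subgroups therefore have unsolvable membership problem.

For the last assertion, consider the computable sequence of tuples
\[ \mathbf t_n=(h_1,\ldots,h_m,\ g_n\alpha',\ \beta',\ \gamma',\ \delta'). \]
Suppose $n\notin I$. Then $H$, $g_n$ and $D'$ generate the free product
\[ H*\langle g_n\rangle*D'=H*\langle g_n\alpha'\rangle*D'. \]
As $\beta',\gamma',\delta'$ freely generate a free subgroup of $D'$, the tuple $\mathbf t_n$ is a free basis.

Suppose instead that $n\in I$. Then $g_n\in H$, so $\mathbf t_n$ generates $H*D'$. This group contains a closed surface group, so it is not free. It contains no $\Z^2$, and a right-angled Artin group without $\Z^2$ is free, so it is not a right-angled Artin group either.

Each of the three properties in Theorem \ref{T:main}(2) thus holds for $\mathbf t_n$ exactly when $n\notin I$.
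\end{proof}

\noindent {\bf Remark.} Every subgroup $\langle\mathbf t_n\rangle$ is itself hyperbolic. So freeness remains undecidable when the subgroup is promised to be hyperbolic. In particular, no algorithm computes a finite presentation for a hyperbolic subgroup of $G$ from a generating set, since the rank of the abelianization would then be computable. In the tuples $(h_1,\ldots,h_m,g_n)$ that rank is $m$ or $m+1$ according as $n\in I$ or not.

\begin{proof}[Proof of Corollary \ref{C:every}]
Let $\Lambda$ be a torsion-free nonelementary hyperbolic group. By Kapovich \cite{kapovich}, it has a malnormal quasiconvex free subgroup of rank two, and $\Lambda$ is hyperbolic relative to this subgroup \cite[Theorem 7.11]{bowditch}. Identify the subgroup with $P<G$, and form $\Lambda*_PG$.

Dahmani's combination theorem \cite[Theorem 0.1]{dahmani} says that if a relatively hyperbolic group is amalgamated along a peripheral subgroup with a finitely generated group, then the result is hyperbolic relative to that group and the remaining peripheral subgroups. So $\Lambda*_PG$ is hyperbolic relative to $G$. A group hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{osin}. Finally $\Lambda\cap G=P$, so $g_n\in\Lambda$ if and only if $n\in I$.
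\end{proof}

\section{Mapping class groups and surface subgroups} \label{S:mod}

We use two embedding theorems. The first combines work of Wise \cite{wise}, Agol \cite{agol}, and Haglund and Wise \cite{haglundwise}.

\begin{theorem}[Wise, Agol, Haglund--Wise] \label{T:special}
A group with a finite $C'(1/6)$ presentation has a finite index subgroup that embeds as an undistorted subgroup of a finitely generated right-angled Artin group.
\end{theorem}

\begin{theorem}[Clay--Leininger--Mangahas] \label{T:clm}
Let $A$ be a finitely generated right-angled Artin group. For every closed surface $S$ of sufficiently large genus, $A$ embeds as an undistorted subgroup of $\Mod(S)$. The embedding can be chosen so that the orbit map to $\T(S)$ is a quasi-isometric embedding for both the Teichm\"uller and Weil--Petersson metrics.
\end{theorem}

This is the main theorem of \cite{clm}, applied to the realization of the defining graph by subsurfaces constructed there. Adding handles away from those subsurfaces gives a realization in every larger genus.

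Let $G$ be as in Theorem \ref{T:hyperbolic}. By these two results, there is a normal subgroup $G'$ of finite index in $G$ with
\[ G'<A<\Mod(S) \]
for a right-angled Artin group $A$ and every $S$ of large genus. Moreover, $G'$ is undistorted in $\Mod(S)$, and its orbits are quasi-isometrically embedded in $\T(S)$ for both metrics.

\begin{proof}[Proof of Theorem \ref{T:main}]
The group $P\cap G'$ is free of finite rank. By Lemma \ref{L:transfer}, it has unsolvable membership problem in $G'$, in $A$ and in $\Mod(S)$, and its distortion in $G'$ has no recursive upper bound. Its distortions in $\Mod(S)$ and $\T(S)$ agree with its distortion in $G'$ up to affine changes of the variable. This proves (1) and the statement about distortion.

For (2), let $\Phi$ be the free group of rank $m+4$, and let $\tau_n\colon\Phi\to G$ send its basis to $\mathbf t_n$. Let $\Phi'$ be the intersection of the kernels of all homomorphisms $\Phi\to G/G'$. It has finite index in $\Phi$; fix a free basis $u_1,\ldots,u_r$ for it. The elements $\tau_n(u_1),\ldots,\tau_n(u_r)$ lie in $G'$. From $n$ we can therefore compute words representing them in the generators of $A$ or of $\Mod(S)$.

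If $n\notin I$, then $\tau_n$ is injective and these elements are a free basis. If $n\in I$, they generate a finite index subgroup of $H*D'$. That subgroup contains a closed surface group and no $\Z^2$, so it is neither free nor a right-angled Artin group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:surface}]
The group $D_0=D\cap G'$ is a closed surface group. Exactly as above, it has unsolvable membership problem in $G'$ and in $\Mod(S)$, and its distortion in $\T(S)$ has no recursive upper bound.

The inclusion $D_0<\Mod(S)$ is the monodromy of a surface bundle over a closed surface, whose fundamental group is an extension
\[ 1\to\pi_1(S)\to\Pi\to D_0\to1. \]
We finish with an orbit argument of the kind used in \cite{bmv}. Choose $c\in\pi_1(S)$ representing a filling curve. Its conjugacy class $[c]$ has finite stabilizer in $\Mod(S)$, and hence trivial stabilizer in the torsion-free group $G'$.

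Given a word representing $f\in G'$, we can compute an element of $\pi_1(S)$ in the class $f[c]$. This element is conjugate to $c$ in $\Pi$ if and only if $f[c]=d[c]$ for some $d\in D_0$, that is, if and only if $f\in D_0$. A solution to the conjugacy problem in $\Pi$ would therefore solve the membership problem for $D_0$ in $G'$, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agol} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. {\em Doc. Math.}, 18:1045--1087, 2013.

\bibitem{bbd} J. Barnard, N. Brady, and P. Dani. Super-exponential distortion of subgroups of CAT$(-1)$ groups. {\em Algebr. Geom. Topol.}, 7:301--308, 2007.

\bibitem{bmv} O. Bogopolski, A. Martino, and E. Ventura. Orbit decidability and the conjugacy problem for some extensions of groups. {\em Trans. Amer. Math. Soc.}, 362:2003--2036, 2010.

\bibitem{bowditch} B. H. Bowditch. Relatively hyperbolic groups. {\em Internat. J. Algebra Comput.}, 22:1250016, 2012.

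\bibitem{hyphydra} N. Brady, W. Dison, and T. R. Riley. Hyperbolic hydra. {\em Groups Geom. Dyn.}, 7:961--976, 2013.

\bibitem{bridson} M. R. Bridson. On the subgroups of right-angled Artin groups and mapping class groups. {\em Math. Res. Lett.}, 20:203--212, 2013.

\bibitem{clm} M. T. Clay, C. J. Leininger, and J. Mangahas. The geometry of right-angled Artin subgroups of mapping class groups. {\em Groups Geom. Dyn.}, 6:249--278, 2012.

\bibitem{cockeminsky} J. Cocke and M. Minsky. Universality of tag systems with $P=2$. {\em J. Assoc. Comput. Mach.}, 11:15--20, 1964.

\bibitem{dahmani} F. Dahmani. Combination of convergence groups. {\em Geom. Topol.}, 7:933--963, 2003.

\bibitem{hydra} W. Dison and T. R. Riley. Hydra groups. {\em Comment. Math. Helv.}, 88:507--540, 2013.

\bibitem{goldsteinturner} R. Z. Goldstein and E. C. Turner. Fixed subgroups of homomorphisms of free groups. {\em Bull. London Math. Soc.}, 18:468--470, 1986.

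\bibitem{gromovhyp} M. Gromov. Hyperbolic groups. In {\em Essays in group theory}, pages 75--263. Springer, 1987.

\bibitem{gromov} M. Gromov. {\em Asymptotic invariants of infinite groups}. London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem{haglundwise} F. Haglund and D. T. Wise. Special cube complexes. {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{ivanov} N. V. Ivanov. {\em Subgroups of Teichm\"uller modular groups}. Transl. Math. Monogr. 115. Amer. Math. Soc., 1992.

\bibitem{kapovich} I. Kapovich. A non-quasiconvexity embedding theorem for hyperbolic groups. {\em Math. Proc. Cambridge Philos. Soc.}, 127:461--486, 1999.

\bibitem{kazachkov} I. Kazachkov. The membership problem for right-angled Artin groups and mapping class groups. Preprint, arXiv:2611.37215, 2026.

\bibitem{kimkoberda} S. Kim and T. Koberda. Anti-trees and right-angled Artin subgroups of braid groups. {\em Geom. Topol.}, 19:3289--3306, 2015.

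\bibitem{koberda} T. Koberda. Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups. {\em Geom. Funct. Anal.}, 22:1541--1590, 2012.

\bibitem{lyndonschupp} R. C. Lyndon and P. E. Schupp. {\em Combinatorial group theory}. Springer, 1977.

\bibitem{mks} W. Magnus, A. Karrass, and D. Solitar. {\em Combinatorial group theory}. Interscience, 1966.

\bibitem{mccarthy} J. McCarthy. A ``Tits-alternative'' for subgroups of surface mapping class groups. {\em Trans. Amer. Math. Soc.}, 291:583--612, 1985.

\bibitem{mihailova} K. A. Mihailova. The occurrence problem for direct products of groups. {\em Dokl. Akad. Nauk SSSR}, 119:1103--1105, 1958.

\bibitem{minsky} M. L. Minsky. {\em Computation: finite and infinite machines}. Prentice-Hall, 1967.

\bibitem{mitra} M. Mitra. Cannon--Thurston maps for trees of hyperbolic metric spaces. {\em J. Differential Geom.}, 48:135--164, 1998.

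\bibitem{osin} D. V. Osin. Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems. {\em Mem. Amer. Math. Soc.}, 179(843), 2006.

\bibitem{rips} E. Rips. Subgroups of small cancellation groups. {\em Bull. London Math. Soc.}, 14:45--47, 1982.

\bibitem{runnels} I. Runnels. Effective generation of right-angled Artin groups in mapping class groups. {\em Geom. Dedicata}, 214:277--294, 2021.

\bibitem{stallings} J. Stallings. Homology and central series of groups. {\em J. Algebra}, 2:170--181, 1965.

\bibitem{wise} D. T. Wise. Cubulating small cancellation groups. {\em Geom. Funct. Anal.}, 14:150--214, 2004.

\end{thebibliography}

\end{document}
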